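\documentclass{scrartcl}

\usepackage[top=2.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\zz}{{\mathbb{Z}}}
\newcommand{\tor}{{\mathbb{T}}}
\newcommand{\re}{{\operatorname{Re}\,}}
\newcommand{\mean}[1]{{\langle #1 \rangle}}
\newcommand{\Gl}{G^{\parallel}}
\newcommand{\Gt}{G^{\perp}}

\begin{document}
\title{\raggedright On the intermediate phase of long-range XY models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We prove that the two-dimensional XY model with couplings $\beta|x|^{-2-\sigma}$ has an intermediate phase when $\sigma<2$ is close to $2$. In this phase the susceptibility is infinite, correlations decay algebraically, and the spontaneous magnetization vanishes. The argument uses a Ward-type inequality, derived from the Lee-Yang theorem, to bound long bonds by their mean-field values along a curve of decreasing external fields. It also yields algebraic decay at all temperatures for $\sigma=2$, an explicit version of Sak's criterion for weak tails, and finite susceptibility at all temperatures for the inverse-square XY chain.
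\bigskip

\section{Introduction}
Let $J\colon \zz^d\to[0,\infty)$ be even and summable with $J(0)=0$. We study the XY model on the torus $\tor=(\zz/N\zz)^d$ with Hamiltonian
\[
H(\theta)=-\frac12\sum_{x,y\in\tor}J_N(x-y)\cos(\theta_x-\theta_y)-h\sum_{x\in\tor}\cos\theta_x,\qquad J_N(x)=\sum_{n\in\zz^d}J(x+Nn),
\]
and Gibbs measure proportional to $e^{-H(\theta)}d\theta$. The inverse temperature is absorbed into $J$ and $h$. For $h>0$ the magnetization $\mean{\cos\theta_0}$ has a limit $m(h)$ as $N\to\infty$, and $m^*=\lim_{h\downarrow0}m(h)$ is the spontaneous magnetization. We write $\Gamma(x)$ for the infinite-volume limit of $\mean{\cos(\theta_0-\theta_x)}$ with free boundary conditions and $h=0$. The susceptibility is $\chi=\sum_x\Gamma(x)$.

The example to keep in mind is
\begin{equation}\label{eq:power}
d=2,\qquad J(x)=\beta|x|^{-2-\sigma},
\end{equation}
where $|\cdot|$ is the Euclidean norm. If $\sigma\ge2$, then $m^*=0$ for all $\beta$~\cite{Pf}, and at low temperature the model is in a Berezinskii-Kosterlitz-Thouless (BKT) phase with $\chi=\infty$~\cite{FS}. If $\sigma<2$, then $m^*>0$ at low temperature~\cite{KP,FILS}. The question is whether the BKT phase disappears as soon as $\sigma<2$, or survives between the disordered and the magnetized phase.

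Heuristically, let $M(t)$ be the size of the correlations at distance $e^t$, and let $\rho(t)$ be the stiffness produced by the bonds shorter than $e^t$. A bond contributes to the stiffness in proportion to the correlation of its endpoints, and spin waves reduce the correlations at a rate proportional to $1/\rho$. This suggests
\begin{equation}\label{eq:ode}
\rho'=\beta e^{(2-\sigma)t}M,\qquad M'=-\frac{a}{\rho}M
\end{equation}
for some $a>0$. The harmonic approximation puts $M=1$ in the first equation, so that $\rho$ diverges whenever $\sigma\le 2$. With the feedback included, however, $\rho$ stays bounded if $2-\sigma$ is small enough in terms of $\beta$, and $M$ decays like a power of the distance. Our main result shows that the model obeys this second scenario.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ with the following property. Let $d=2$, $\beta\ge1$ and $\kappa=e^{-K\beta}$, and suppose that $J(x)\le\beta|x|^{-4+\kappa}$ for $x\neq0$. Then
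\[
m(h)\le h^{\kappa}\qquad\text{and}\qquad \Gamma(x)\le K\beta\,|x|^{-\kappa/2}
\]
for all $0<h\le1$ and $x\ne0$. In particular, $m^*=0$.
\end{theorem}

The couplings allowed here decay more slowly than $|x|^{-4}$ and may generate a transient random walk, so Mermin-Wagner theorems do not apply to them. The theorem implies that the model~\eqref{eq:power} has two distinct phase transitions for all $\sigma<2$ close to $2$ (Theorem~\ref{thm:phases}). The susceptibility diverges at a value of $\beta$ that stays bounded as $\sigma\uparrow2$, whereas the magnetization appears only at $\beta\asymp\log\frac1{2-\sigma}$. Theorem~\ref{thm:main} also gives algebraic decay at $\sigma=2$. The method of McBryan and Spencer~\cite{MS} gives such decay for $\sigma>2$~\cite{MMR,GV}, but at $\sigma=2$ the bounds known to us are only logarithmic~\cite{MMR}.

The existence of the intermediate phase is disputed in the physics literature. Fisher, Ma and Nickel~\cite{FMN} placed the boundary between long-range and short-range behavior at $\sigma=2$. Sak~\cite{Sak} argued instead that a tail $|x|^{-d-\sigma}$ is irrelevant when $2-\sigma<\eta$, where $\eta$ is the correlation exponent of the short-range model. At the BKT point one expects $\eta=1/4$, and a proof has recently been announced~\cite{OAI}. On the basis of renormalization group equations of the same form as~\eqref{eq:ode}, Giachetti, Defenu, Ruffo and Trombettoni~\cite{GDRT} predicted an intermediate phase for $7/4<\sigma<2$. Xiao, Yao, Zhang, Fan and Deng~\cite{XYZFD} concluded from simulations that there is instead a single transition, directly into the magnetized phase, for all $\sigma<2$. We know of no earlier rigorous result on this question. For long-range percolation, the long-range side of Sak's picture is treated in~\cite{Hu}, which also discusses the difficulty of the crossover.

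Our results decide the question in favor of~\cite{GDRT} for $\sigma$ near $2$, but they do not reach the threshold $7/4$. For the pure power law~\eqref{eq:power} we give no explicit range of $\sigma$, so we make no claim about the particular values simulated in~\cite{XYZFD}. For a weak tail added to nearest-neighbor couplings, we prove the irrelevance part of Sak's criterion with $\eta$ replaced by $1/(2\pi\beta+1)$ (Theorem~\ref{thm:weak}).

The idea behind the proof comes from the work of Brennecke and von Soosten~\cite{BvS} on the Ising mean-field equations. They observed that the Lee-Yang theorem gives the magnetization a positive real part in complex fields, so that the total truncated correlation is at most $m/h$. This bound plays the role of the Ward identity in random matrix theory. It shows that weak, spread-out couplings act through their mean field, and it can be exploited along a suitable curve in $h$. For the XY model the corresponding statement is
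\begin{equation}\label{eq:idea}
\frac1{\ell^d}\sum_{|x|\le\ell}\mean{\cos(\theta_0-\theta_x)}\le C\left(m^2+\frac{m}{h\ell^d}\right).
\end{equation}
We apply~\eqref{eq:idea} with a different field at each length scale $\ell$. This bounds the stiffness at a given field by the magnetization at larger fields, which is the first equation in~\eqref{eq:ode}. The second equation comes from combining Bogoliubov's inequality~\cite{Me} with an inequality of Dunlop and Newman~\cite{DN}. That combination goes back to Lebowitz and Penrose~\cite{LP}, who used it to show that the longitudinal susceptibility diverges in an ordered phase. Here it is closed into a differential inequality for $m(h)$.

Section~\ref{sec:proof} proves~\eqref{eq:idea} and the differential inequality, and then follows the solution of~\eqref{eq:ode} to obtain Theorem~\ref{thm:main}. Section~\ref{sec:app} treats power-law couplings, weak tails, and the inverse-square chain.

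\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
The two lemmas below hold for $d\in\{1,2\}$. Until we let $N\to\infty$, the symbol $m=m(h)$ denotes the magnetization on the torus at a field $h>0$. Functions on $\tor$ are regarded as periodic functions on $\zz^d$, and $C,c$ denote positive absolute constants. We set
\[
\Gl(x)=\mean{\cos\theta_0\cos\theta_x}-m^2,\qquad \Gt(x)=\mean{\sin\theta_0\sin\theta_x},
\]
\[
\Gamma_h(x)=\mean{\cos(\theta_0-\theta_x)}=m^2+\Gl(x)+\Gt(x).
\]
Functions that are odd under $\theta\mapsto-\theta$ have zero mean.

We rely on two classical theorems. The first is Ginibre's inequality~\cite{Gi}. If $-H$ is a non-negative linear combination of functions $\cos(n\cdot\theta)$ with integer vectors $n$, then
\begin{equation}\label{eq:ginibre}
\mean{\cos(n\cdot\theta)\cos(n'\cdot\theta)}\ge\mean{\cos(n\cdot\theta)}\mean{\cos(n'\cdot\theta)}
\end{equation}
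for all integer vectors $n,n'$. It follows that $\Gl\ge0$, that $m$ and $\Gamma_h\geq0$ increase with $h$ and $J$, and that $\Gamma(x)\le\liminf_{N}\Gamma_h(x)$.

The second is the Lee-Yang theorem for plane rotators~\cite{Du,LS}. Replace each term $h\cos\theta_x$ by $\frac12(u_xe^{i\theta_x}+v_xe^{-i\theta_x})$. Then the partition function $Z(u,v)$ has no zeros in
\[
\Omega=\{\re u_x>0\text{ and }\re v_x>0\text{ for all }x\}.
\]
In particular the limiting pressure is analytic for $h>0$, which is why the magnetization converges as $N\to\infty$.

We will also use integration by parts. For any vector field $X=\sum_x\varphi_x\partial_{\theta_x}$ with constant coefficients,
\begin{equation}\label{eq:ibp}
\mean{XF}=\mean{F\,XH}.
\end{equation}
The first lemma is the two-component version of~\cite[Lemma~2.1]{BvS}. Rotation invariance turns the Lee-Yang bound into an equality, and this determines the signs of the correlations. These signs can also be obtained from duplicate-variable inequalities.

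\begin{lemma}\label{lem:ward}
We have $0\le\Gl\le\Gt$ and $\sum_{x\in\tor}\Gt(x)=m/h$. Consequently, for all $\ell\ge1$ and $h'\ge h$,
\begin{equation}\label{eq:ward}
A_h(\ell):=\frac1{\ell^d}\sum_{x\in\zz^d,\,|x|\le\ell}\Gamma_h(x)\le C\left(m(h')^2+\frac{m(h')}{h'\min(\ell,N)^d}\right).
\end{equation}
\end{lemma}
\begin{proof}
Let $f(u,v)=\mean{e^{i\theta_0}}=2\partial_{u_0}\log Z$ on $\Omega$, and fix all variables except $u_0$. Integrating over $\theta_0$ produces the Bessel function $I_0\big(\sqrt{(u_0+U)(v_0+V)}\big)$, where $U$ and $V$ are bounded functions of the other angles. Hence $Z$ is an entire function of $u_0$ of order at most $1/2$. Its zeros $\zeta_j$ satisfy $\re\zeta_j\le0$, and Hadamard's theorem gives $f=2\sum_j(u_0-\zeta_j)^{-1}$. Thus $\re f\ge0$ on $\Omega$.

Choose signs $s_x,s_x'\in\{-1,1\}$ and let $F(z)$ be the value of $f$ at
\[
u_x=h\,\frac{1+s_xz}{1-s_xz},\qquad v_x=h\,\frac{1+s_x'z}{1-s_x'z}.
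\]
Then $F$ is holomorphic on the unit disc with $\re F\ge0$ and $F(0)=m$, so $|F'(0)|\le2m$. On the other hand,
\[
F'(0)=h\sum_{x\in\tor}\Big(s_x\big(\Gl(x)-\Gt(x)\big)+s_x'\big(\Gl(x)+\Gt(x)\big)\Big).
\]
Optimizing over the signs yields
\[
h\sum_{x\in\tor}\max\big(|\Gl(x)|,|\Gt(x)|\big)\le m.
\]
Applying~\eqref{eq:ibp} to $\sin\theta_0$ with $\varphi\equiv1$ gives $h\sum_{x\in\tor}\Gt(x)=m$. The maximum must therefore equal $\Gt(x)$ at every $x$, which proves the first assertion.

For~\eqref{eq:ward}, use $\Gamma_h\le\Gamma_{h'}$ and the bound $\Gamma_{h'}\le m^2+2\Gt$ at the field $h'$. The ball $|x|\le\ell$ covers each point of $\tor$ at most $C\max(1,\ell/N)^d$ times.
\end{proof}

The next lemma bounds the logarithmic derivative
\[
p=\frac{h\,m'(h)}{m(h)}=\frac hm\sum_{x\in\tor}\Gl(x)\in[0,1]
\]
from below. The bound involves the energy cost of a twist on the scale $R$,
\[
E_R=\sum_{x\in\zz^d}J(x)\min\left(1,\frac{|x|^2}{R^2}\right)\Gamma_h(x).
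\]

\begin{lemma}\label{lem:diff}
Let $1\le R<N/4$ and $V=hmR^d$. Then
\begin{equation}\label{eq:diff}
\frac{1}{1+CE_R/(hm)}\le p+C\min\big(V,\sqrt{pV}\big).
\end{equation}
Moreover, $\Gt(x)\le CE_R/h^2$ whenever the torus distance from $x$ to $0$ exceeds $2R$.
\end{lemma}
\begin{proof}
Take $F=\sum_x\varphi_x\sin\theta_x$ in~\eqref{eq:ibp}. The Cauchy-Schwarz inequality and the identity $\mean{(XH)^2}=\mean{X^2H}$ give Bogoliubov's inequality
\begin{equation}\label{eq:bog}
m^2\|\varphi\|_2^4\le\mean{F^2}\Big(hm\|\varphi\|_2^2+\frac12\sum_{z\in\zz^d}J(z)\Gamma_h(z)\|\varphi-\varphi_{\cdot+z}\|_2^2\Big),
\end{equation}
where the norms are taken on $\tor$. We choose $\varphi_x=(R-\operatorname{dist}(x,0))_+$. This function is $1$-Lipschitz and $\|\varphi\|_2^2\ge cR^{d+2}$, so
\[
\|\varphi-\varphi_{\cdot+z}\|_2^2\le C\|\varphi\|_2^2\min(1,|z|^2/R^2).
\]
Since $\Gt\ge0$, we also have $\mean{F^2}\le\|\varphi\|_2^2\sum_{|x|\le2R}\Gt(x)$. Therefore
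\begin{equation}\label{eq:local}
\frac hm\sum_{|x|\le2R}\Gt(x)\ge\frac1{1+CE_R/(hm)}.
\end{equation}
The same sum over the whole torus equals $1$ by Lemma~\ref{lem:ward}. The remaining terms thus satisfy $\frac hm\Gt(x)\le CE_R/(hm)$, which is the last assertion.

We next recall the Dunlop-Newman inequality and its proof. Let $\theta'$ be an independent copy of $\theta$, and apply~\eqref{eq:ginibre} in the doubled system to $\cos(\theta_0+\theta_0')$ and $\cos(\theta_x-\theta_x')$. Each of these has mean $m^2$. The mean of their product is
\[
\mean{\cos(\theta_0+\theta_x)}\mean{\cos(\theta_0-\theta_x)}=\big(m^2+\Gl(x)\big)^2-\Gt(x)^2.
\]
It follows that
\begin{equation}\label{eq:dn}
\Gt(x)^2\le\Gl(x)\big(\Gl(x)+2m^2\big).
\end{equation}
In particular, $\Gt\le\Gl+\min\big(m^2,m\sqrt{2\Gl}\big)$. Sum this over $|x|\le2R$ and use the Cauchy-Schwarz inequality for the square root. The left side of~\eqref{eq:local} is then at most $p+C\min(V,\sqrt{pV})$.
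\end{proof}

Now let $d=2$ and suppose that $J(x)\le\beta|x|^{-2-\sigma}$ with $1\le\sigma\le2$. If $|x|\le e^r\le e|x|$, then $|x|^{-2-\sigma}\le e^4e^{-(2+\sigma)r}$. Integrating over such $r$ and summing over $x$ shows that
\begin{equation}\label{eq:scales}
E_R\le C\beta\int_0^\infty e^{-\sigma r}\min\left(1,\frac{e^{2r}}{R^2}\right)A_h(e^r)\,dr
\end{equation}
for every $R>0$.

To prove Theorem~\ref{thm:main} we take $\sigma=2-\kappa$. Let $a\in(0,1]$ be an absolute constant, to be fixed below, and put $\rho_*=\beta e^{2\beta/a}$. We take $K$ so large that $\kappa=e^{-K\beta}\le a/(4\rho_*)$ for all $\beta\ge1$. Let $(\rho,M)$ solve~\eqref{eq:ode} with $\rho(0)=\beta$ and $M(0)=1$.

The function $g=\rho'=\beta e^{\kappa t}M$ is positive and satisfies $g'=(\kappa-a/\rho)g$. Hence
\[
g=\beta+\kappa(\rho-\beta)-a\log(\rho/\beta).
\]
At $\rho=\rho_*$ the right side would be at most $\beta+a-2\beta\le0$, so $\rho$ never reaches $\rho_*$. In particular $g$ is decreasing, and for all $t\geq0$
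\begin{equation}\label{eq:odebounds}
g(t)\le\beta\le\rho(t)<\rho_*,\qquad M(t)\le e^{-at/\rho_*}\le e^{-4\kappa t}.
\end{equation}
We will follow the magnetization along the curve
\[
h(t)=\frac{\rho(t)e^{-2t}}{\sqrt{M(t)}}.
\]
By~\eqref{eq:odebounds}, this curve satisfies $h(t)\ge e^{-2t}$ and
\begin{equation}\label{eq:speed}
(\log h)'=\frac g\rho-2+\frac a{2\rho}\le-\frac12.
\end{equation}

\begin{lemma}\label{lem:curve}
If $a$ is small enough, then $m(h(t))^2<M(t)$ for all $t\ge0$ with $e^t<N/4$.
\end{lemma}
\begin{proof}
The claim holds at $t=0$ because $m<1$. Suppose that $t$ is the first time at which equality occurs. We apply Lemma~\ref{lem:diff} at the field $h=h(t)$ with $R=e^t$. At this field
\[
hm=\rho(t)e^{-2t},\qquad V=\rho(t).
\]
For $r\le t$ we use~\eqref{eq:ward} with $h'=h(r)\ge h$. Since $m(h(r))^2\le M(r)$, this gives
\[
A_h(e^r)\le C\left(M(r)+\frac{M(r)}{\rho(r)}\right)\le CM(r).
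\]
For $r\ge t$, the choice $h'=h$ gives $A_h(e^r)\le CM(t)$ in the same way. Inserting both bounds into~\eqref{eq:scales}, we find
\[
E_R\le Ce^{-2t}\left(\int_0^tg(r)\,dr+g(t)\right)\le C\rho(t)e^{-2t}=Chm.
\]
Now~\eqref{eq:diff} yields $c\le p+C\sqrt{p\rho(t)}$. Since $p\le1\le\rho(t)$, we conclude that $p\ge c_1/\rho(t)$, where the absolute constant $c_1>0$ does not depend on $a$.

On the other hand, $t$ is the first time of equality, so the derivative of $\log\big(m(h(t))^2/M(t)\big)$ is non-negative there. By~\eqref{eq:speed},
\[
0\le2p\,(\log h)'(t)+\frac a{\rho(t)}\le\frac a{\rho(t)}-p.
\]
This is a contradiction if $a=\min(1,c_1/2)$.
\end{proof}

Given $0<h\le1$, let $t=\frac12\log(1/h)$. Then $h\le h(t)$, so for all large $N$
\[
m(h)\le m(h(t))\le\sqrt{M(t)}\le e^{-2\kappa t}=h^\kappa.
\]
Letting $N\to\infty$ proves the first bound of Theorem~\ref{thm:main}.

For the second bound we may assume that $|x|\ge3$. Put $R=|x|/3$. Since $A_h\le C$ and $\sigma\ge1$, the estimate~\eqref{eq:scales} gives $E_R\le C\beta/|x|$. Lemmas~\ref{lem:ward} and~\ref{lem:diff} then show that, for large $N$,
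\[
\Gamma_h(x)\le m^2+2\Gt(x)\le h^{2\kappa}+\frac{C\beta}{|x|h^2}.
\]
Choosing $h=|x|^{-1/4}$ and letting $N\to\infty$ gives $\Gamma(x)\le C\beta|x|^{-\kappa/2}$. Taking $K\ge C$ finishes the proof. \qed

\section{Three applications}\label{sec:app}
We begin with the phase diagram of the power-law model~\eqref{eq:power}. By Ginibre's inequality, $\chi$ and $m^*$ increase with $\beta$, so there are two thresholds
\[
\beta_\chi(\sigma)=\sup\{\beta:\chi<\infty\},\qquad\beta_c(\sigma)=\sup\{\beta:m^*=0\}.
\]
The first is positive by the usual high-temperature bounds. We use the following form of the Fr\"ohlich-Spencer theorem~\cite{FS,vEL}. There is $\beta_{\mathrm{BKT}}<\infty$ such that the nearest-neighbor model $J(x)=\beta\mathbf 1_{|x|=1}$ on $\zz^2$ satisfies $\Gamma(x)\ge c/|x|$ for all $\beta\ge\beta_{\mathrm{BKT}}$ and $x\neq0$.

\begin{theorem}\label{thm:phases}
There is $\sigma_0<2$ such that, for $\sigma_0<\sigma<2$, the model~\eqref{eq:power} satisfies
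\[
\beta_\chi(\sigma)\le\beta_{\mathrm{BKT}}<c\log\frac1{2-\sigma}\le\beta_c(\sigma)\le C\log\frac1{2-\sigma}.
\]
For $\beta_{\mathrm{BKT}}\le\beta\le c\log\frac1{2-\sigma}$ we have $m^*=0$ and $\chi=\infty$, and $\Gamma(x)$ lies between two decaying powers of $|x|$.
\end{theorem}
\begin{proof}
The couplings dominate the nearest-neighbor ones. Hence $\Gamma(x)\ge c/|x|$ and $\chi=\infty$ for $\beta\ge\beta_{\mathrm{BKT}}$. Write $s=2-\sigma$. Theorem~\ref{thm:main} applies for $1\le\beta\le K^{-1}\log(1/s)$, and its conclusions extend to smaller $\beta$ by monotonicity. This proves everything except the upper bound on $\beta_c$.

That bound is a standard consequence of the infrared bound~\cite{FILS,Bi}. The couplings dominate the reflection positive couplings $\beta|x|_1^{-2-\sigma}$, for which $m^*>0$ as soon as
\[
\beta>C\int_{[-\pi,\pi]^2}\frac{dk}{\omega(k)},\qquad\omega(k)=\sum_{x\neq0}\frac{1-\cos(k\cdot x)}{|x|_1^{2+\sigma}}.
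\]
Keeping only the terms with $|x|\le\max(1,1/|k|)$ gives $\omega(k)\ge c|k|^2(e^{su}-1)/s$, where $u=1+\log_+(1/|k|)$. The integral is therefore at most
\[
C+C\int_1^\infty\frac{s\,du}{e^{su}-1}=C+C\log\frac1{1-e^{-s}}\le C\log\frac1s.\qedhere
\]
\end{proof}

The second application concerns a weak tail added to nearest-neighbor couplings, which is the setting of Sak's argument. Here the range of $\sigma$ can be made explicit. The exponent $\eta$ below agrees with the spin-wave exponent $1/(2\pi\beta)$ to leading order as $\beta\to\infty$.

\begin{theorem}\label{thm:weak}
Let $d=2$, $\beta>0$ and $0\le2-\sigma<\eta:=1/(2\pi\beta+1)$. There is $\varepsilon>0$ such that $J(x)\le\beta\mathbf 1_{|x|=1}+\varepsilon|x|^{-2-\sigma}$ implies
\[
m(h)\le2h^{1/\delta}\quad\text{for all }h>0,\qquad\text{where }\delta=8\pi\beta+3.
\]
\end{theorem}
\begin{proof}
Note that $\eta=4/(\delta+1)$. Fix $h_*>0$ and let $N$ be large in terms of $h_*$. Suppose that the inequality $m(h)<2h^{1/\delta}$ fails on the torus for some $h\ge h_*$, and let $h$ be the largest such field. Then
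\[
m=2h^{1/\delta},\qquad p\le1/\delta,\qquad h\le2^{-\delta}\le1/8.
\]
Define $R$ by $hm=2R^{-2}$. For $1\le\ell\le R$, apply~\eqref{eq:ward} with $h'=\ell^{-2\delta/(\delta+1)}\ge h$. For $\ell\ge R$, apply it with $h'=h$. This gives $A_h(\ell)\le C\min(\ell,R)^{-\eta}$.

We bound the contribution of the tail by~\eqref{eq:scales} on the scale $1/|k|$. Since $\sigma+\eta>2$,
\[
\sum_{x}J(x)\big(1-\cos(k\cdot x)\big)\Gamma_h(x)\le\beta|k|^2+C\varepsilon\left(\frac{|k|^2}{\sigma+\eta-2}+R^{-2}\right).
\]
The proof of~\eqref{eq:bog} also applies to the complex function $\varphi_x=e^{ik\cdot x}$, for $k\in(-\pi,\pi]^2$ in the dual torus. With a constant $C'$ depending only on $\beta$ and $\sigma$, it yields
\[
\widehat{\Gt}(k)\ge\frac{1}{1+C'\varepsilon}\cdot\frac{m^2}{hm+\beta|k|^2}.
\]
Let $w$ be the real function on $\tor$ with Fourier transform
\[
\hat w(k)=\frac{\mathbf 1\{|k|^2\le4\pi hm\}}{hm+\beta|k|^2}.
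\]
The disc in the numerator lies inside $(-\pi,\pi)^2$. Put $B=1/(1+4\pi\beta)=2/(\delta-1)$. Evaluating the Riemann sums gives, as $N\to\infty$ and uniformly over the possible values of $h$,
\[
hm\|w\|_2^2=B+o(1),\qquad\|w\|_\infty=\frac{\log(1+4\pi\beta)}{4\pi\beta}+o(1)\le\sqrt B+o(1).
\]
The last step uses $\log(1+y)\le y/\sqrt{1+y}$. By Parseval's identity, \eqref{eq:dn} and the Cauchy-Schwarz inequality,
\[
\left(\frac{m^2\|w\|_2^2}{1+C'\varepsilon}\right)^2\le\Big(\sum_{x\in\tor}w(x)\Gt(x)\Big)^2\le\frac{pm}h\left(\frac{pm}h\|w\|_\infty^2+2m^2\|w\|_2^2\right).
\]
Multiplying by $h^2/(m^2B)$, we obtain
\[
\frac{B}{(1+C'\varepsilon)^2}-o(1)\le p^2+2p\le\frac{2\delta+1}{\delta^2}.
\]
But $(2\delta+1)/\delta^2<2/(\delta-1)=B$. This is a contradiction when $\varepsilon$ is small in terms of $\beta$ and $\sigma$ and $N$ is large. The theorem follows by letting $N\to\infty$ and then $h_*\to0$.
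\end{proof}

Suppose that $2-\sigma<1/(2\pi\beta_{\mathrm{BKT}}+1)$, and apply Theorem~\ref{thm:weak} with $\beta$ slightly above $\beta_{\mathrm{BKT}}$. It follows that the nearest-neighbor model with a sufficiently weak tail has an interval of temperatures on which $\chi=\infty$ and $m^*=0$. With the numerical value $\beta_{\mathrm{BKT}}\approx1.12$~\cite{Ha}, this covers $1.88\le\sigma<2$, about half of the range predicted in~\cite{GDRT}.

Our last application is to the borderline case in one dimension, $J(x)=\beta/x^2$. Simon~\cite{Si} proved that $m^*=0$ at all temperatures. Kosterlitz~\cite{Ko} predicted that there is no transition at all, while \v{S}im\'anek~\cite{Sim} argued from the harmonic approximation that the susceptibility is infinite at low temperature. See~\cite{SZ} for related rigorous results. The next theorem confirms that the susceptibility never diverges.

\begin{theorem}\label{thm:chain}
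Let $d=1$, $\beta\ge1$ and $J(x)\le\beta/x^2$. Then $m(h)\le e^{C\beta}h$ for all $h>0$, and $\chi\le2e^{C\beta}$.
\end{theorem}
\begin{proof}
We work on the torus with $h_*\le h\le1$. Lemma~\ref{lem:ward} gives, for $1\le R<N/4$,
\[
E_R\le\beta\sum_{x\in\zz}\frac{m^2+2\Gt(x)}{\max(R,|x|)^2}\le C\beta\left(\frac{m^2}R+\frac m{hR^2}\right).
\]
Write $y=\beta m^2$ and $R=V/(hm)$. Then~\eqref{eq:diff} becomes
\begin{equation}\label{eq:chain}
\frac1{1+Cy(V^{-1}+V^{-2})}\le p+C\min\big(V,\sqrt{pV}\big).
\end{equation}
The magnetization is bounded below by its value at $J=0$. Hence~\eqref{eq:chain} holds for all $V\in[hm,\beta]$ once $N$ is large in terms of $h_*$ and $\beta$.

We first take $V=\max(1,y)$. This gives $p\ge c_2/\max(1,y)$ with an absolute constant $c_2>0$, that is,
\[
\frac{dy}{d\log h}=2py\ge2c_2\min(1,y).
\]
Since $y\le\beta$, we have $y\le1$ at $h_1=e^{-\beta/(2c_2)}$, and $y\le(h/h_1)^{2c_2}$ for $h\le h_1$.

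For $h\le h_1$ we next take $V=y^{1/3}$, which lies in $[hm,1]$. Now~\eqref{eq:chain} gives
\[
-\frac{d\log(m/h)}{d\log h}=1-p\le Cy^{1/3}\le C\left(\frac h{h_1}\right)^{2c_2/3}.
\]
The right side has a bounded integral with respect to $dh/h$ on $(0,h_1]$. Therefore $m/h\le C/h_1$ for $h\le h_1$, and the same bound is trivial for $h\ge h_1$. Letting $N\to\infty$ and $h_*\to0$ proves the first claim.

By Lemma~\ref{lem:ward}, we have $\sum_{|x|\le\ell}\Gamma(x)\le(2\ell+1)m(h)^2+2m(h)/h$. The second claim follows by letting $h\to0$ and then $\ell\to\infty$.
\end{proof}

\end{document}
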